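\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Grnn}{\operatorname{Gr}_{\geq0}(k,n)}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\K}{\mathcal K}
\newcommand{\Ot}{\widetilde O}

\begin{document}

\title[Numerical rank and planar partition functions]{Numerical rank in the positive Grassmannian and planar partition functions in nearly linear time}
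\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a point of the totally nonnegative Grassmannian $\Grnn$, or the normalized response matrix of a planar electrical network with $n$ boundary vertices, is determined up to error $\eta$ by $n\polylog(n/\eta)$ parameters. Nothing is assumed about the graph or its weights. We use this to compute the partition function of the ferromagnetic Ising model on any planar graph with $N$ vertices, to relative error $\varepsilon$, in $N\polylog(N/\varepsilon)$ arithmetic operations. The algorithm is deterministic, and also applies to spanning trees and to well conditioned dimer models.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a weighted planar bipartite graph in a disk with $n$ boundary vertices. Its boundary measurement is a point of the totally nonnegative Grassmannian $\Grnn$ \cite{Pos}, and if $\Gamma$ is reduced, the twist of Muller and Speyer \cite{MS} recovers the weights up to gauge. For an electrical network, the corresponding object is the response matrix. The response matrices of well connected networks form an open set of dimension $\binom n2$ \cite{CdV,CIM}, and the conductances can be recovered by the Pfaffian formulas of Kenyon and Wilson \cite{KW} or by the electrical twist of George \cite{Geo}. Thus, the boundary carries quadratically many independent parameters.

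The same count governs the cost of the direct problem. The partition functions of dimers, spanning trees and the Ising model on a planar graph with $N$ vertices are given by determinants. To evaluate them, one cuts the graph along curves crossing about $\sqrt N$ edges and combines the dense matrices that describe the parts. This is \emph{nested dissection}. It takes $O(N^{3/2})$ operations \cite{LRT}, or $O(N^{\omega/2})$ if $n\times n$ matrices can be multiplied in $O(n^\omega)$ operations, $\omega>2$ (see \cite{AY}).

The aim of this paper is to show that, at finite precision, positivity leaves only about $n$ of these parameters visible, and that dense matrix multiplication can therefore be avoided. Call an $n\times n$ matrix \emph{circular nonnegative} if each of its circular submatrices is totally nonnegative up to signs of rows and columns (Definition~\ref{def:circ}). Response matrices and Ising boundary correlation matrices are examples. Let $s_j$ denote the $j$th largest singular value. Everything rests on the following inequality.

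\begin{theorem}[cf.~Section~\ref{sec:cross}]\label{thm:cross}
Let $M$ be a circular nonnegative $n\times n$ matrix with $\|M\|\leq1$, and let $A,B,C,D\subset[n]$ be disjoint sets in cyclic order. Then, for all $j\geq1$,
\[
\min\bigl(s_j(M_{A,C}),\,s_j(M_{B,D})\bigr)\leq 4n\,e^{-j/15}.
\]
\end{theorem}

In other words, a planar network cannot transmit many independent signals in two crossing directions. To prove this, we glue the disk into a torus and use the formula for the area of the amoeba of a Harnack curve.

Label the sides of an $n$-gon by $[n]$, so that each diagonal divides $[n]$ into two cyclic intervals $I$ and $I^c$. Let $P_X$ denote the orthogonal projection onto a subspace $X\subset\R^n$.

\begin{theorem}[cf.~Section~\ref{sec:tri}]\label{thm:rank}
Let $0<\eta<\frac12$. Let $M$ be either a circular nonnegative $n\times n$ matrix with $\|M\|\leq1$, or $P_X$ for some $X\in\Grnn$.
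\begin{enumerate}
\item There is a triangulation of the $n$-gon such that, for each of its diagonals, $M_{I,I^c}$ is within $\eta$ of a matrix of rank $O(\log^2n\,\log(n/\eta))$.
\item The set of all such $M$ is covered by $\exp O(n\log^2n\,\log^2(n/\eta))$ balls of radius $\eta$ in the operator norm.
\end{enumerate}
\end{theorem}

For comparison, the whole Grassmannian needs $\exp\Theta(k(n-k)\log(1/\eta))$ balls when $\eta$ is small. One consequence is that the inverse map for electrical networks has Lipschitz constant at least $\exp(cn/\log^2n)$ on every well connected graph, even for conductances in $[1,2]$ (Corollary~\ref{cor:inverse}).

Our main result turns this obstruction for the inverse problem into an algorithm for the direct problem. By an \emph{operation} we mean an arithmetic operation, square root or comparison of real numbers. We do not analyze rounding errors.

\begin{theorem}[cf.~Section~\ref{sec:alg}]\label{thm:alg}
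There is a deterministic algorithm with the following property. Given a planar bipartite graph with $N$ vertices and positive edge weights, an upper bound $\kappa$ for the condition number $\|K\|\|K^{-1}\|$ of its Kasteleyn matrix, and $0<\varepsilon<\frac12$, it computes the dimer partition function to relative error $\varepsilon$ in $N\polylog(N\kappa/\varepsilon)$ operations.
\end{theorem}

For electrical networks and the Ising model, the condition number can always be controlled.

\begin{theorem}[cf.~Section~\ref{sec:models}]\label{thm:models}
Let $G$ be a connected simple planar graph with $N$ vertices. The following can be computed deterministically to relative error $\varepsilon$:
\begin{enumerate}
\item the weighted number of spanning trees of $G$, for conductances in $[1/U,U]$, in $N\polylog(NU/\varepsilon)$ operations;
\item the zero-field Ising partition function of $G$, for arbitrary couplings $J_e>0$ given by the numbers $e^{-2J_e}$, in $N\polylog(N/\varepsilon)$ operations.
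\end{enumerate}
\end{theorem}

To our knowledge, no nearly linear algorithm was known for either quantity, even for constant $\varepsilon$. Note that $\varepsilon$ is the relative error in the partition function itself, and not in the free energy per site. The powers of the logarithm are absolute constants which we have not tried to optimize.

Compressing the dense matrices in nested dissection is a well established idea. It underlies the hierarchical matrices of Hackbusch \cite{Hac} and the fast direct solvers of \cite{Mar,XCGL}, and our clusters and blocks are a variant of theirs. The rank bounds of \cite{BH,SSO} allow rough coefficients. However, they are proved for uniformly elliptic equations on regular discretizations, and their constants depend on the ellipticity. We make no such assumptions, and in exchange our blocks depend on the network. Planar Laplacian systems can be solved in nearly linear time by iterative methods \cite{KM}, but these do not yield the determinant. The approximation algorithms for Laplacian determinants that begin with \cite{DPPR} apply to all graphs and take superlinear time. Finally, the tropical counterpart of total positivity is the Monge property, which Fakcharoenphol and Rao \cite{FR} used to speed up nested dissection for shortest paths.

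We close the introduction with two questions. For general dimer weights, $\kappa$ can be exponentially large, and then Theorem~\ref{thm:alg} is of no use. A gauge transformation changes $\kappa$, but changes the partition function only by a known factor.

\begin{problem}
Find a gauge with polynomially bounded $\kappa$ in nearly linear time.
\end{problem}

The low rank matrices that we construct need not come from planar networks.

\begin{problem}
Is every normalized response matrix within $\eta$ of the response matrix of a planar network with $n\polylog(n/\eta)$ edges?
\end{problem}

\section{Background on the dimer model and total positivity}

Throughout, $n\geq2$, implied constants are absolute, and $\|\cdot\|$ is the Euclidean or operator norm. We write $M_{A,C}$ for the submatrix with rows $A$ and columns $C$. The \emph{numerical rank} $\rk_\eta M$ is the least rank of a matrix within $\eta$ of $M$, which is also the number of singular values exceeding $\eta$. It does not increase on passing to a submatrix. A matrix is \emph{totally nonnegative} if all its minors are nonnegative, and $\Grnn$ is the set of $k$-dimensional subspaces of $\R^n$ whose Pl\"ucker coordinates $\Delta_I$ can be chosen to be nonnegative.

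\subsection{Kasteleyn matrices and boundary measurement}

Let $\Gamma$ be a connected plane bipartite graph with positive edge weights. Give the edges signs whose product around each bounded face of length $2\ell$ is $(-1)^{\ell+1}$. Such signs can be found in linear time. The \emph{Kasteleyn matrix} $K$ is the signed weighted adjacency matrix, with rows indexed by black vertices and columns by white vertices. If $K$ is square, then $|\det K|$ is the \emph{dimer partition function}, the weighted number of perfect matchings \cite{Kas}. We also need the version with boundary.

\begin{proposition}[\cite{Pos,Spe}; see also \cite{AGPR}]\label{prop:meas}
Suppose that $n$ white vertices of degree one on the outer face of $\Gamma$ are declared to be boundary vertices, and that some matching covers all the other vertices. Then the boundary values of the vectors in $\ker K$ form a subspace of $\R^n$ which, after changing the signs of some coordinates, lies in $\Grnn$ for some $k$.
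\end{proposition}

This point of $\Grnn$ is the boundary measurement of $\Gamma$.

\subsection{Circular nonnegative matrices}

\begin{definition}\label{def:circ}
A real $n\times n$ matrix $M$ is \emph{circular nonnegative} if, whenever $i_1,\dots,i_\ell,j_\ell,\dots,j_1$ are distinct and in cyclic order, the matrix $(M_{i_pj_q})_{p,q=1}^\ell$ can be made totally nonnegative by changing the signs of some rows and columns.
\end{definition}

Response matrices of planar electrical networks are circular nonnegative \cite{CdV,CIM}, and so are the boundary correlation matrices of planar ferromagnetic Ising models \cite{Lis}.

\begin{example}\label{ex:chart}
Let $X\in\Grnn$, and choose $S$ with $\Delta_S(X)$ maximal. There is a unique $n\times n$ matrix $M^X$ supported on $S\times S^c$ such that
\[
X=\Bigl\{x\in\R^n\Bigm| x_j=\sum_{i\in S}x_iM^X_{ij}\text{ for all }j\notin S\Bigr\}.
\]
Its entries are $\pm\Delta_{S\setminus i\cup j}/\Delta_S$, so $\|M^X\|\leq n$. Moreover, $M^X$ is circular nonnegative. Indeed, by cyclic symmetry we may assume that the chosen rows precede the chosen columns. The sign of the entry $(i,j)$ is then $(-1)^{\#(S\cap(i,j))}$, which is a row sign times a column sign. Once these signs are removed, the nonzero minors are the ratios $\Delta_{S\setminus I\cup J}/\Delta_S$ \cite[Sections 3--5]{Pos}.
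\end{example}

\subsection{Harnack curves}

Let $p(z,w)$ be a Laurent polynomial with two-dimensional Newton polygon. Its \emph{Ronkin function} is the convex function
\[
\mathcal N(x,y):=\frac1{4\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}\log|p(e^{x+i\theta},e^{y+i\phi})|\,d\theta\,d\phi .
\]
If $(a,b)$ is a vertex of the Newton polygon and $p_{ab}$ is the corresponding coefficient, then \cite{PR}
\begin{equation}\label{eq:vertex}
\mathcal N(x,y)\geq\log|p_{ab}|+ax+by.
\end{equation}
The \emph{characteristic polynomial} of a weighted bipartite graph on the torus is
\[
p(z,w)=\sum_{a,b}(-1)^{ab+a+b}Z_{ab}\,z^aw^b,
\]
where $Z_{ab}$ is the weighted number of perfect matchings whose difference with a reference matching has homology class $(a,b)$.

\begin{theorem}[\cite{KOS,MR,PR}]\label{thm:harnack}
Let $p$ be the characteristic polynomial of a bipartite graph on the torus with positive weights, and suppose that its Newton polygon is two-dimensional. For every Borel set $\Omega\subset\R^2$, the set of subgradients of $\mathcal N$ at points of $\Omega$ has area at most $\operatorname{Area}(\Omega)/\pi^2$.
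\end{theorem}

Indeed, $p=0$ is a Harnack curve \cite[Theorem 5.1]{KOS}, so its amoeba has the maximal possible area \cite{MR}. By \cite{PR}, the Monge--Amp\`ere measure of $\mathcal N$ is then $\pi^{-2}$ times Lebesgue measure on the amoeba, and it vanishes elsewhere.

\section{The crossing inequality}\label{sec:cross}

In this section, we prove Theorem~\ref{thm:cross}. The passage from directed networks on the torus to dimers used below is standard; see \cite{Izo}.

\begin{lemma}\label{lem:corner}
Let $U$ be a totally nonnegative $2j\times2j$ matrix whose minors are all at most $1$. Let $\alpha$ and $\beta$ be its upper right and lower left $j\times j$ minors. Then $\min(\alpha,\beta)\leq4^je^{-j^2/15}$.
\end{lemma}

\begin{proof}
Totally positive matrices are dense among totally nonnegative ones, so after perturbing and rescaling we may assume that $U$ is totally positive. Then $U$ is the path matrix of a connected planar network with positive weights, directed from left to right \cite{FZ}. Redraw the network in a square as follows. The sources $1,\dots,j$ lie on the left side and the sinks $j+1,\dots,2j$ on the right side, both from top to bottom. The sources $j+1,\dots,2j$ lie on the bottom side and the sinks $1,\dots,j$ on the top side, both from left to right.

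Identify opposite sides of the square. For $i\leq j$, this joins sink $j+i$ to source $i$, which we record by a factor $z$, and sink $i$ to source $j+i$, which we record by a factor $w$. The polynomial
\[
p(z,w):=\det\left(I-U\begin{bmatrix}0&wI\\ zI&0\end{bmatrix}\right)
\]
is the weighted sum over collections of vertex-disjoint directed cycles on the torus, with sign $(-1)^{\#\text{cycles}}$. No cycle is contractible, since the network in the square is acyclic. Hence, a collection of class $(a,b)$ consists of $\gcd(a,b)$ parallel cycles, and its sign is $(-1)^{ab+a+b}$.

Split each vertex into a black vertex carrying the incoming edges and a white vertex carrying the outgoing edges, joined by an edge of weight $1$. The incoming edges at a vertex are consecutive, so the result is a bipartite graph on the torus. Its perfect matchings correspond to collections of disjoint cycles. Therefore, $p$ is a characteristic polynomial.

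The Newton polygon of $p$ lies in $[0,j]^2$. It has vertices $(0,0)$, $(j,0)$ and $(0,j)$, with coefficients $1$, $\pm\alpha$ and $\pm\beta$. Expanding in principal minors gives $|p|\leq4^j$ on the unit torus, so $\mathcal N(0,0)\leq j\log4$. Let $\lambda:=-\log\min(\alpha,\beta)\geq0$, and consider the Legendre transform
\[
\mathcal N^*(a,b):=\sup_{x,y}\bigl(ax+by-\mathcal N(x,y)\bigr).
\]
We have $\mathcal N^*\geq-j\log4$ everywhere. By \eqref{eq:vertex} and convexity, $\mathcal N^*\leq\lambda$ on the triangle spanned by the three vertices. Thus, its oscillation on this triangle is at most $h:=\lambda+j\log4$.

Let $\Theta:=\{(a,b)\mid a,b\geq j/4,\ a+b\leq3j/4\}$, which has area $j^2/32$. Moving a point of $\Theta$ by $\pm j/4$ in either coordinate keeps it in the large triangle. So every subgradient of $\mathcal N^*$ at a point of $\Theta$ lies in $\Omega:=[-4h/j,4h/j]^2$. Consequently, every point of $\Theta$ is a subgradient of $\mathcal N$ at a point of $\Omega$, and Theorem~\ref{thm:harnack} gives
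\[
\frac{j^2}{32}\leq\frac{64h^2}{\pi^2j^2}.
\]
Hence, $h\geq\pi j^2/\sqrt{2048}\geq j^2/15$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cross}]
Let $\eta$ be the minimum, and assume that $\eta>0$. By the Cauchy--Binet formula, the squares of the $j\times j$ minors of $M_{A,C}$ sum to at least $\eta^{2j}$. There are at most $n^{2j}$ such minors, so one of them has absolute value at least $(\eta/n)^j$. The same holds for $M_{B,D}$.

Take the rows and columns of these two minors. List the rows in cyclic order, starting with those in $A$, and the columns in reverse cyclic order, starting with those in $D$. After changing signs, we obtain a totally nonnegative $2j\times2j$ matrix with the two minors in its upper right and lower left corners. All its minors are at most $1$ because $\|M\|\leq1$. Lemma~\ref{lem:corner} now gives $(\eta/n)^j\leq4^je^{-j^2/15}$.
\end{proof}

\begin{example}
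Let $n$ be even, and join boundary vertex $i$ to $n+1-i$ by a unit resistor for each $i\leq n/2$. The block of the response matrix between the two halves of $[n]$ has $n/2$ equal nonzero singular values. So the minimum in Theorem~\ref{thm:cross} is needed. By rotating this example, we see that the triangulation in Theorem~\ref{thm:rank} must depend on $M$.
\end{example}

\section{Low rank structure}

\subsection{Clusters and blocks}

\begin{definition}
A \emph{rule} declares some unordered pairs of disjoint nonempty subsets of $[n]$ to be \emph{good}, subject to two conditions:
\begin{enumerate}
\item a pair is good if one of its members is a singleton;
\item if $A,B,C,D$ are disjoint and in cyclic order, then $\{A,C\}$ or $\{B,D\}$ is good.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:clusters}
Given a rule, there is a binary tree of subsets of $[n]$, called \emph{clusters}, with root $[n]$, singleton leaves and depth $O(\log n)$, which has the following property. The children $T',T''$ of a cluster $T$ are complementary cyclic intervals of $T$, and $T'\times T''$ is a disjoint union of $O(\log n)$ products $A\times C$, where $\{A,C\}$ is a good pair of cyclic intervals of $T$. To find these, it suffices to test $O(\log n)$ pairs of subsets of $T$.
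\end{lemma}

\begin{proof}
If $|T|\leq7$, halve $T$ and use singletons. Otherwise, divide $T$ into four cyclic intervals of size at least $|T|/8$. By condition (2), we can name them $U,I,V,J$ in cyclic order so that $\{I,J\}$ is good. Record $I\times J$. We will distribute $U$ and $V$ among $I$ and $J$, so that $I\times J$ is always the disjoint union of the recorded products.

While $|U|\geq2$, halve $U$ so that $U',U'',I,J$ are in cyclic order. Then $\{U'',J\}$ or $\{U',I\}$ is good. In the first case, record $U''\times J$, add $U''$ to $I$, and replace $U$ by $U'$. In the second case, record $I\times U'$, add $U'$ to $J$, and replace $U$ by $U''$. When $|U|=1$, record $U\times J$ and add $U$ to $I$.

Treat $V$ in the same way, and set $T':=I$ and $T'':=J$. Both have size at most $7|T|/8$, so the recursion has depth $O(\log n)$.
\end{proof}

We call the products $A\times C$ and their transposes the \emph{blocks} of $T$. The blocks of all clusters partition the off-diagonal positions of an $n\times n$ matrix, and each row or column meets $O(\log^2n)$ of them. A diagonal of the $n$-gon \emph{splits} a cluster if the cluster has elements on both sides of it.

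\begin{lemma}\label{lem:triangulate}
There is a triangulation of the $n$-gon in which every diagonal splits at most one cluster of each depth.
\end{lemma}

\begin{proof}
We assign to each cluster $T$ a convex, possibly degenerate, polygon $R_T$ whose vertices are vertices of the $n$-gon and whose sides include the elements of $T$. Start with the whole $n$-gon. Since $T'$ and $T''$ are cyclic intervals of $T$, some chord of $R_T$ separates them, and it cuts $R_T$ into $R_{T'}$ and $R_{T''}$. These chords do not cross, so they extend to a triangulation.

Two clusters of equal depth lie on opposite sides of one of the chords. A diagonal of the triangulation lies weakly on one side of that chord, so it cannot split the cluster on the other side.
\end{proof}

\subsection{Triangulations with small ranks}\label{sec:tri}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
First let $M$ be circular nonnegative. Put $\eta':=\eta/n$ and $r:=\lceil15\log(4n/\eta')\rceil$. Call $\{A,C\}$ good if both $M_{A,C}$ and $M_{C,A}$ have $\rk_{\eta'}\leq r$. Theorem~\ref{thm:cross}, applied to the four cyclic rotations of $(A,B,C,D)$, shows that this is a rule.

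Keep the diagonal entries of $M$, and replace each block by its best approximation of rank at most $r$. The resulting matrix $\widetilde M$ differs from $M$ by at most $\eta'$ in each entry, so $\|\widetilde M-M\|\leq\eta$. For a diagonal of the triangulation in Lemma~\ref{lem:triangulate}, the set $I\times I^c$ meets only blocks of split clusters. There are $O(\log^2n)$ of these blocks. Hence, $\widetilde M_{I,I^c}$, and likewise $\widetilde M_{I^c,I}$, has rank $O(r\log^2n)$. This proves (1) for $M$.

The factors of the blocks of $\widetilde M$ have $O(rn\log^2n)$ entries in total, and these can be taken to lie in $[-1,1]$. Rounding them and the diagonal entries to $O(\log(n/\eta))$ bits changes $\widetilde M$ by at most $\eta$. The clusters and blocks are specified by $O(n\log^2n)$ bits. This proves (2) for circular nonnegative matrices.

Now let $X\in\Grnn$. Apply the above to $M^X/n$ (Example~\ref{ex:chart}) with $\eta/n$ in place of $\eta$. We get $\widetilde M$ with $\|\widetilde M-M^X\|\leq\eta$, and we may set its entries outside $S\times S^c$ to zero. Let $\widetilde X$ be the subspace defined by $\widetilde M$ as $X$ is defined by $M^X$. Then $\|P_{\widetilde X}-P_X\|\leq\eta$. Since there are at most $2^n$ choices of $S$, this gives (2).

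For (1), let $X_1$ and $X_2$ consist of the vectors in $\widetilde X$ supported on $I$ and on $I^c$ respectively. The codimension of $X_1\oplus X_2$ in $\widetilde X$ is $\operatorname{rank}\widetilde M_{I,I^c}+\operatorname{rank}\widetilde M_{I^c,I}$. This codimension is also the rank of $P_{\widetilde X}-P_{X_1}-P_{X_2}$, which has the same $I\times I^c$ submatrix as $P_{\widetilde X}$.
\end{proof}

The projection $P_X$ need not be circular nonnegative. It nevertheless satisfies a weaker crossing inequality.

\begin{corollary}\label{cor:proj}
There is $r=O(\log^2n\log(n/\eta))$ with the following property. If $X\in\Grnn$ and $A,B,C,D$ are disjoint and in cyclic order, then $(P_X)_{A,C}$ or $(P_X)_{B,D}$ has $\rk_\eta\leq r$.
\end{corollary}

\begin{proof}
We may assume that the four sets are nonempty intervals covering $[n]$. Label each vertex of the $n$-gon by the set containing the next side, and take the triangulation from Theorem~\ref{thm:rank}. Some diagonal has labels $\{A,C\}$ or $\{B,D\}$. Otherwise, the labels would define a simplicial map from a disk to a $4$-cycle with degree one on the boundary.

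A diagonal with labels $\{A,C\}$ separates $B$ from $D$, so $(P_X)_{B,D}$ is a submatrix of $(P_X)_{I,I^c}$. The other case is symmetric.
\end{proof}

\subsection{Finding the blocks}

The volume estimate in the next proof is the usual one for greedy approximation; compare \cite{DPW}.

\begin{proposition}\label{prop:compress}
Let $X$ lie in $\Grnn$ up to signs of coordinates, and let $0<\eta<\frac14$. Given $P'$ with $\|P'-P_X\|\leq\eta$, one can find in $n^2\polylog(n/\eta)$ operations:
\begin{enumerate}
\item clusters, blocks and a triangulation as in Lemmas~\ref{lem:clusters} and~\ref{lem:triangulate};
\item a matrix $\widetilde P$ with $\|\widetilde P-P_X\|\leq7n\eta$, each block of which is given as a sum of at most $\min(n,\polylog(n/\eta))$ terms $uv^T$ with $\|u\|\leq1$ and $\|v\|\leq2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Changing signs of coordinates does not affect the singular values of submatrices, so Corollary~\ref{cor:proj} applies. Take $r\geq1$ as there, and let $r':=r\lceil\log(1/\eta)\rceil$. To test a pair $\{A,C\}$, run Gram--Schmidt on the columns of $P'_{A,C}$ for $r'$ steps, or until the residual vanishes, always choosing the longest residual column as pivot. Do the same for $P'_{C,A}$. Call the pair good if all residual columns have length at most $6\eta$.

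Suppose that $\rk_\eta(P_X)_{A,C}\leq r$. Then $s_1(P'_{A,C})\leq2$ and $s_{r+1}(P'_{A,C})\leq2\eta$. The lengths of the pivots are nonincreasing, and their product is the volume spanned by $r'$ columns. This volume is at most $s_1\cdots s_{r'}\leq2^{r'}\eta^{r'-r}$. So the last pivot, and hence every residual column, has length at most $2\eta^{1-r/r'}\leq2e\eta<6\eta$. The same applies to $P'_{C,A}$, since $P_X$ is symmetric. By Corollary~\ref{cor:proj}, we have defined a rule.

Apply Lemma~\ref{lem:clusters}. Keep the diagonal of $P'$, and replace each block by its projection onto the span of its pivots. This changes each entry by at most $6\eta$. A test inside a cluster $T$ costs $O(r'|T|^2)$ operations, and $\sum_T|T|^2=O(n^2\log n)$.
\end{proof}

\section{Cutting planar graphs}

Total positivity is available only for parts of the graph that are disks, whereas the usual nested dissection produces parts with holes. In this section, we construct a dissection into disks. The cost of avoiding holes is that a disk may have to be cut into many parts at once. These parts come in layers, and Lemma~\ref{lem:nd} will show that they can still be reassembled quickly.

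\subsection{Pieces}

A \emph{piece} $Q$ is a connected plane graph together with some half-edges, called \emph{legs}, that lie in its outer face $o$. We require every vertex to have degree at most $3$, counting legs. Let $v(Q)$ and $b(Q)$ be the numbers of vertices and legs. \emph{Cutting} an edge replaces it by two legs.

Let $F$ be a set of edges, and let $F^*$ be the subgraph of the dual graph formed by their duals. Call $F$ \emph{admissible} if $F^*$ is connected and contains $o$. Cutting an admissible set merges all faces along $F$ into the outer face. Hence, the resulting components are again pieces, and their bounded faces are faces of $Q$.

We use the following consequence of Miller's cycle separator theorem \cite{Mil}. Given nonnegative weights on the vertices of $Q$, one can find in linear time a set $F_0$ of $O(\sqrt{v(Q)})$ edges such that $F_0^*$ is connected, and each component of $Q\setminus F_0$ is a single vertex or has at most $\frac23$ of the weight. To see this, apply Miller's theorem to the second barycentric subdivision of $Q$, and let $F_0$ consist of the closed edges that meet the cycle.

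\begin{lemma}\label{lem:cut}
Let $Q$ be a piece with $v\geq2$ vertices and $b$ legs. In $O(v\log v)$ operations, one can cut an admissible set to obtain pieces $Q_i$ with $v_i$ vertices and $b_i$ legs, and group these into layers numbered by integers, so that:
\begin{enumerate}
\item each cut edge joins pieces in equal or consecutive layers;
\item for each $i$, either $v_i\leq\frac23v$ or $b_i\leq\frac34b$;
\item $\sum_ib_i^2\leq\frac34b^2+O(v)$;
\item if $\beta_j$ is the number of legs in layer $j$, then $\sum_j\beta_j^2+b\sum_j\beta_j=O(v+b^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v$ is bounded, cut all edges and use one layer. Otherwise, let $c_0$ be a large constant and consider two cases.

\emph{Case 1: $b\geq c_0\sqrt v$.} Weight each vertex by its number of legs, and take $F_0$ as above. The boundary of the outer face is connected and carries all the weight, so one of its edges is cut. Thus, $F_0$ is admissible. For large $c_0$, we have $2|F_0|\leq b/30$. Then $b_i\leq\frac7{10}b$ and $\sum_ib_i\leq\frac{31}{30}b$, so (1)--(4) hold with one layer.

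\emph{Case 2: $b<c_0\sqrt v$.} Take $F_0$ for unit weights. Let $o=f_0,f_1,\dots,f_d$ be a shortest dual path from $o$ to $F_0^*$, and let $e_s$ be the edge that it crosses between $f_{s-1}$ and $f_s$. If $d=0$, cut $F_0$ and use one layer. Now assume that $d\geq1$.

The \emph{depth} of a face is its dual distance from $o$, and the depth of a vertex is the least depth of a face containing it. Since degrees are at most $3$, the depths of the faces at a vertex differ by at most one. For $0\leq t<d$, let $Z_t$ be the component of the graph induced on vertices of depth at least $t$ that contains the vertices of all the faces in $F_0^*$. Then $Z_0=Q$, and the sets $Z_t$ are nested. Both ends of $e_s$ have depth $s-1$, and they lie in $Z_{s-1}$ because they are joined to $F_0$ along the boundaries of $f_s,\dots,f_d$.

For $1\leq t<d$, let $\partial Z_t$ be the set of edges leaving $Z_t$. The vertices of depth less than $t$ induce a connected graph, so the complement of $Z_t$ is connected. Hence, $(\partial Z_t)^*$ is a cycle. This cycle passes through $f_t$, since $f_t$ contains the ends of $e_{t+1}$, which are in $Z_t$, and those of $e_t$, which are not. Each edge of $\partial Z_t$ joins a vertex of depth $t$ to a vertex of $Z_{t-1}\setminus Z_t$. In particular,
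\begin{equation}\label{eq:level}
1\leq|\partial Z_t|\leq3\,|Z_{t-1}\setminus Z_t|.
\end{equation}

Set $t_0:=0$. Given $t_{j-1}$, let $t_j$ be the least $t\in(t_{j-1},d)$ with $|\partial Z_t|\leq t-t_{j-1}$. Stop if there is no such $t$. Also stop, \emph{early}, as soon as $|\partial Z_{t_j}|\leq b/2$. Let $t_m$ be the last number chosen, and put $\ell_j:=t_j-t_{j-1}$. By \eqref{eq:level} and the minimality of $t_j$, we have $\ell_j^2=O(|Z_{t_{j-1}}\setminus Z_{t_j}|)$. Therefore,
\begin{equation}\label{eq:ell}
\sum_{j=1}^m\ell_j^2=O(v),\qquad\text{and}\qquad\ell_j\geq|\partial Z_{t_j}|>b/2\quad\text{for }1\leq j<m.
\end{equation}
If we did not stop early, the same argument gives $d-t_m=O(\sqrt v)$.

Cut $\partial Z_{t_1},\dots,\partial Z_{t_m}$ and $e_1,\dots,e_{t_m}$. If we did not stop early, also cut $e_{t_m+1},\dots,e_d$ and $F_0$. This set of edges is admissible. For $j\leq m$, let layer $j$ consist of the pieces in $Z_{t_{j-1}}\setminus Z_{t_j}$, and let layer $m+1$ consist of those in $Z_{t_m}$. Then (1) holds.

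With $\ell_0:=b$, we have $\beta_j\leq\ell_{j-1}+3\ell_j$ for $j\leq m$, and $\beta_{m+1}=O(\sqrt v)$. By \eqref{eq:ell}, both $\sum_j\beta_j^2$ and $b\sum_j\beta_j$ are $O(v)$. This gives (3) and (4).

If we stopped early, then $Z_{t_m}$ is a single piece with at most $b/2$ legs. Every other piece, in either case, contains no edge of $F_0$, so it has at most $\frac23v$ vertices. This gives (2). The sets $Z_t$ and the numbers $|\partial Z_t|$ are found by adding the vertices in order of decreasing depth with a union--find structure.
\end{proof}

\subsection{Nested dissection with layers}

The next lemma adapts the arguments of \cite{LT,GT}.

\begin{lemma}\label{lem:nd}
Let $\mathcal G$ be a planar graph with $m$ nodes and degree at most $4$. Suppose that its nodes are divided into layers of sizes $m_j$, and that edges join only equal or consecutive layers. Let $H$ be a positive definite matrix with at most $q$ variables at each node, which couples variables only at equal or adjacent nodes. Then a Cholesky factorization of $H$, in a suitable order, can be computed in $q^3\sum_jm_j^2\cdot\polylog(qm)$ operations, and has $q^2m\polylog(m)$ nonzero entries.
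\end{lemma}

\begin{proof}
Give each node in layer $j$ the weight $m_j$, and let $w(Z)$ be the weight of a connected set $Z$ of nodes. We claim that $Z$ has a nonempty separator of size at most
\[
s_Z:=c_1\min\bigl(|Z|^{1/2},w(Z)^{1/3}\bigr)
\]
which leaves components of size at most $\frac23|Z|$. Here $c_1$ is a constant.

The first bound is the planar separator theorem \cite{LT}. For the second, put $t:=w(Z)^{1/3}$, and call a layer \emph{thin} if it contains at most $t$ nodes of $Z$. Starting from the layer of the median node of $Z$, go weakly left and weakly right to the nearest thin layers, and remove their nodes. The parts beyond them have size at most $|Z|/2$. The nodes of $Z$ between them have weight greater than $t$, so there are at most $t^2$ of them. The planar separator theorem splits these by removing $O(t)$ more nodes. This proves the claim.

Recurse on the components, and eliminate the separators from the bottom up. The recursion has depth $O(\log m)$. For sets $Z\subset Z'$ in the recursion, let $x_{Z,Z'}$ be the number of nodes of the separator of $Z'$ that lie in or next to $Z$, and let $x_Z:=\sum_{Z'\supset Z}x_{Z,Z'}$. Eliminating the separator of $Z$ involves at most $x_Z$ nodes. So it takes $O(q^3s_Zx_Z^2)$ arithmetic operations and creates $O(q^2s_Zx_Z)$ entries of the factor.

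Fix $Z'$, and sum over the sets $Z\subset Z'$ of a given depth. Since these sets are disjoint and degrees are at most $4$, we have $\sum_Zx_{Z,Z'}\leq5s_{Z'}$. As $s_Z\leq s_{Z'}$, it follows that
\[
\sum_Zs_Zx_{Z,Z'}^2=O(w(Z')),\qquad\sum_Zs_Zx_{Z,Z'}=O(|Z'|).
\]
The sets $Z'$ of a given depth are also disjoint, and the total weight is $\sum_jm_j^2$. Finally, $x_Z^2\leq O(\log m)\sum_{Z'}x_{Z,Z'}^2$. Summing over both depths completes the proof.
\end{proof}

\section{Computing the partition function}\label{sec:alg}

In this section, we prove Theorem~\ref{thm:alg}. We write $\Ot$ to hide factors $\polylog(N\kappa/\varepsilon)$.

\subsection{Variables on edges}

We may assume that $\Gamma$ is simple and connected, and that its largest weight is $1$. Replace each vertex of degree greater than $3$ by a chain of vertices of the same color, joined through degree two vertices by edges with entries $+1$ and $-1$. These are uncontraction moves. They preserve the partition function and multiply $N$ by at most a constant. The new Kasteleyn matrix is related to $K\oplus I$ by row and column operations whose matrices and inverses have norm $N^{O(1)}$. So we may assume that all degrees are at most $3$, that all weights are at most $1$, and that $\|K^{-1}\|\leq N^{O(1)}\kappa$. Thus, $\Gamma$ is a piece without legs.

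Put a variable $y_e$ on each edge. At a black vertex, impose the equation $\sum_eK_ey_e=0$. At a white vertex with edges $e_1,\dots,e_\ell$, impose the equations $y_{e_i}-y_{e_{i+1}}=0$ for $1\leq i<\ell$. Let $\K$ be the square matrix of this system. Eliminating the white equations shows that $|\det\K|=|\det K|$ and that $\|\K^{-1}\|=O(1+\|K^{-1}\|)$. We can therefore fix a known number $\sigma\leq1$ with
\[
\|\K^{-1}\|\leq1/\sigma=N^{O(1)}\kappa.
\]

Let $Q$ be a piece obtained from $\Gamma$ by repeatedly cutting admissible sets. Let $\K_Q$ be the matrix of the equations at its vertices, with one variable for each edge and each leg. Then $\|\K_Q\|\leq3$, and:
\begin{enumerate}
\item[(a)] $\|\K_Qy\|\geq\sigma\|y\|$ if $y$ vanishes on the legs;
\item[(b)] for every $g$, the equation $\K_Qy=g$ has a solution with $\|y\|\leq\sqrt2\|g\|/\sigma$.
\end{enumerate}
For (a), extend $y$ by zero to $\Gamma$. For (b), extend $g$ by zero, solve on $\Gamma$ and restrict to $Q$; each edge of $\Gamma$ gives at most two variables of $Q$.

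Let $X_Q\subset\R^{b(Q)}$ consist of the values on the legs of the vectors in $\ker\K_Q$, and put $P_Q:=P_{X_Q}$. End each leg at a black vertex with a white boundary vertex, and extend each leg at a white vertex to a path of length two with entries $\pm1$. The bounded faces of the resulting graph are faces of $\Gamma$. By (a) and (b), some maximal minor of $\K_Q$ containing all edge columns is nonzero, so Proposition~\ref{prop:meas} applies. Hence, $X_Q$ is totally nonnegative up to signs of coordinates.

Define $\vol(Q)>0$ by letting $\vol(Q)^2$ be the sum of the squares of the maximal minors of $\K_Q$ that contain all edge columns. In particular, $\vol(\Gamma)=|\det K|$.

\subsection{Gluing}

Suppose that cutting an admissible set $F$ divides $Q$ into pieces $Q_i$. Let $y$ be a vector indexed by $F$ and the legs of $Q$. It determines a vector $y_i$ on the legs of each $Q_i$. Let $\Pi$ be the coordinate projection onto the legs of $Q$, and put
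\[
Ey:=\bigl((I-P_{Q_i})y_i\bigr)_i,\qquad Y:=\ker E,\qquad\rho:=\sum_i\operatorname{rank}(I-P_{Q_i}).
\]
Then $\Pi Y=X_Q$. The number $\rho$ is known, since by (a) and (b) the rank of $I-P_{Q_i}$ is the number of equations of $Q_i$ minus its number of edges.

\begin{lemma}\label{lem:glue}
Let $\gamma:=\sigma/10$. Then $E$ has rank $\rho$, and:
\begin{enumerate}
\item $\|Ey\|\geq\gamma\operatorname{dist}(y,Y)$ for all $y$;
\item $\|\Pi y\|\geq\gamma\|y\|$ for all $y\in Y$;
\item $\displaystyle\frac{\vol(Q)^2}{\prod_i\vol(Q_i)^2}=\lim_{\Lambda\to\infty}\Lambda^{-\rho}\det(\Lambda E^TE+\Pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $y$ to a vector $\hat y$ on $Q$ by using, on the edges of each $Q_i$, the vector in $\ker\K_{Q_i}$ with leg values $P_{Q_i}y_i$. Then $\|\K_Q\hat y\|\leq3\|Ey\|$. By (b), $\hat y$ is within $3\sqrt2\|Ey\|/\sigma$ of $\ker\K_Q$, which proves (1). If $y\in Y$, then $\K_Q\hat y=0$, and (a) gives $\|\hat y-\Pi y\|\leq3\|\Pi y\|/\sigma$. This proves (2).

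By (a) and (b), there are invertible matrices $g_i$ such that
\[
g_i\K_{Q_i}=\begin{bmatrix}I&*\\0&E_i\end{bmatrix},
\]
where the first block of columns corresponds to edges and $E_i$ has orthonormal rows. Then $E_i^TE_i=I-P_{Q_i}$, and $|\det g_i|=1/\vol(Q_i)$ by the Cauchy--Binet formula. Let $\widehat Ey:=(E_iy_i)_i$. This matrix has $\rho$ rows, which are independent by (b) for $Q$, and $\widehat E^T\widehat E=E^TE$.

Applying all the $g_i$ to $\K_Q$ shows that the left side of (3) is the sum of the squares of the maximal minors of $\widehat E$ containing the columns $F$. Expanding $\det(\Lambda\widehat E^T\widehat E+\Pi)$ in principal minors gives the same sum as the coefficient of $\Lambda^\rho$, with no higher powers.
\end{proof}

In what follows, $O^*(\eta)$ denotes a number or matrix of norm at most $(N/\gamma)^{O(1)}\eta$. We assume that $\eta$ is at most a sufficiently large fixed power of $\gamma/N$.

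\begin{lemma}\label{lem:penalty}
Let $\|\widetilde E-E\|\leq\eta$, and put $H:=\eta^{-1}\widetilde E^T\widetilde E+\Pi$. Then $H$ is positive definite, $\|H^{-1}\|=O(\gamma^{-2})$, and
\[
\Pi H^{-1}\Pi=P_Q+O^*(\eta),\qquad\eta^\rho\det H=\frac{\vol(Q)^2}{\prod_i\vol(Q_i)^2}\bigl(1+O^*(\eta)\bigr).
\]
\end{lemma}

\begin{proof}
The nonzero singular values of $E$ lie in $[\gamma,\sqrt2]$. So the $\rho$ largest singular values of $\widetilde E$ agree with them up to factors $1+O^*(\eta)$, and the others are at most $\eta$. Let $\widetilde Y$ be the span of the right singular vectors for the latter. On $\widetilde Y$, we have $\|Ey\|\leq2\eta\|y\|$. Since $\dim\widetilde Y=\dim Y$, Lemma~\ref{lem:glue}(1) gives $P_{\widetilde Y}=P_Y+O^*(\eta)$.

Write $\Pi_Y$ and $\Pi_{\widetilde Y}$ for the compressions of $\Pi$ to these subspaces. By Lemma~\ref{lem:glue}(2), both are at least $\gamma^2/2$. In the decomposition $\widetilde Y\oplus\widetilde Y^\perp$,
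\[
H=\begin{bmatrix}\Pi_{\widetilde Y}+O(\eta)&O(1)\\O(1)&\eta^{-1}(D+O(\eta))\end{bmatrix},
\]
where $D\geq\gamma^2/2$ is diagonal with the $\rho$ largest squared singular values as entries. Taking Schur complements gives
\[
H^{-1}=(\Pi_Y^{-1}\oplus0)+O^*(\eta),\qquad\eta^\rho\det H=\det\Pi_Y\cdot\prod_{j\leq\rho}s_j(E)^2\cdot\bigl(1+O^*(\eta)\bigr).
\]
Now $\Pi(\Pi_Y^{-1}\oplus0)\Pi$ is the orthogonal projection onto $\Pi Y=X_Q$. The same computation with $\widetilde E=E$ and $\eta\to0$ identifies $\det\Pi_Y\prod_{j\leq\rho}s_j(E)^2$ with the limit in Lemma~\ref{lem:glue}(3).
\end{proof}

The matrix $H$ has dense blocks. The next proposition replaces it by a sparse matrix.

\begin{proposition}\label{prop:step}
Let $Q$ be cut as in Lemma~\ref{lem:cut}, and suppose that each $P_{Q_i}$ is known up to error $\eta$. Then one can compute $P_Q$ up to error $O^*(\eta)$, and $\vol(Q)/\prod_i\vol(Q_i)$ up to relative error $O^*(\eta)$, in $(v(Q)+b(Q)^2)\polylog(N/\eta)$ operations.
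\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:compress} to each $Q_i$ to get a matrix $\widetilde P_i$. (For a piece with one leg, keep the given number.) By Lemma~\ref{lem:cut}(3), this is within the stated cost. Put $\widetilde Ey:=((I-\widetilde P_i)y_i)_i$. After multiplying $\eta$ by $O(N)$, we have $\|\widetilde E-E\|\leq\eta$. Define $H$ as in Lemma~\ref{lem:penalty}.

Let $\mathcal T_i$ be the plane tree dual to the triangulation for $Q_i$, with the legs of $Q_i$ as its leaf edges. If $b_i\leq2$, use a star instead. Consider a term $uv^T$ in a block of a cluster $T$. For each directed edge $\vec e$ of the subtree spanned by $T$, introduce an auxiliary variable $z_{\vec e}$. Its intended value is $\sum_jv_j(y_i)_j$, summed over the leaves $j$ behind $\vec e$. Its \emph{defining equation} says that $z_{\vec e}=v_j(y_i)_j$ if $\vec e$ starts at the leaf $j$, and otherwise that $z_{\vec e}$ is the sum of the variables on the other edges of the subtree entering the tail of $\vec e$.

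The supports of $u$ and $v$ are disjoint. So the entry of $uv^Ty_i$ at a leaf $j\in T$ is $u_j$ times the intended value on the edge entering $j$. Thus, there is a linear map $\mathcal E(y,z)$ which equals $\widetilde Ey$ when all defining equations hold, and each of whose coordinates involves variables on one leaf edge only. Let $\xi(y,z)$ be the vector of errors in the defining equations, and define the quadratic form
\[
H^+(y,z):=\eta^{-3}\|\xi(y,z)\|^2+\eta^{-1}\|\mathcal E(y,z)\|^2+\|\Pi y\|^2.
\]

We first compare $H^+$ with $H$. The substitution $(y,z)\mapsto(y,\xi)$ is unitriangular. Each $z_{\vec e}$ is its intended value plus a sum of distinct coordinates of $\xi$, and there are $N^{O(1)}$ variables. Hence, $\mathcal E=\widetilde Ey+R\xi$ with $\|R\|\leq N^{O(1)}$. Since
\[
2\eta^{-1}|\langle\widetilde Ey,R\xi\rangle|\leq\|\widetilde Ey\|^2+\eta^{-2}\|R\xi\|^2,
\]
the form $H^+$ agrees with $\eta^{-3}\|\xi\|^2+H(y)$ up to a factor $1+O^*(\eta)$. Therefore, if there are $a$ auxiliary variables, then $\eta^{3a}\det H^+=(1+O^*(\eta))\det H$. Also, the $y$-block of $(H^+)^{-1}$ is $H^{-1}+O^*(\eta)$. By Lemma~\ref{lem:penalty}, it suffices to compute $\det H^+$ and to solve $b(Q)$ linear systems with matrix $H^+$.

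Join the trees $\mathcal T_i$ by identifying the two leaf edges that correspond to each edge of $F$, and discard the leaves. This gives a plane graph of degree at most $3$, with half-edges for the legs of $Q$. Its line graph $\mathcal G$ is planar and has degree at most $4$. Each variable lives at a node of $\mathcal G$, and $H^+$ couples only equal or adjacent nodes. By Lemma~\ref{lem:triangulate}, an edge of $\mathcal T_i$ lies in the subtrees of $O(\log N)$ clusters. So each node carries $\polylog(N/\eta)$ variables.

Put each node of $\mathcal G$ in the layer of its piece, using the lower layer for an edge of $F$. By Lemma~\ref{lem:cut}(1), adjacent nodes lie in equal or consecutive layers, and layer $j$ has $O(\beta_j)$ nodes. By Lemma~\ref{lem:nd}, up to factors $\polylog(N/\eta)$, the Cholesky factorization costs $\sum_j\beta_j^2$ operations and each solve costs $\sum_j\beta_j$. The factorization gives the determinant, and Lemma~\ref{lem:cut}(4) gives the stated bound.
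\end{proof}

\subsection{The recursion}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Starting from $\Gamma$, apply Lemma~\ref{lem:cut} repeatedly until all pieces are single vertices. Every piece other than $\Gamma$ has between $1$ and $3N$ legs. Along a chain of nested pieces, $v$ never increases, and at each step either $v$ shrinks by a factor $\frac23$ or $b$ shrinks by a factor $\frac34$. The first happens $O(\log N)$ times, and the second at most $O(\log N)$ times in a row. So the recursion has depth $D=O(\log^2N)$.

At each depth, $\sum v(Q)\leq N$. By Lemma~\ref{lem:cut}(3) and induction on the depth, we also have $\sum b(Q)^2=O(N)$ at each depth.

For a single vertex, $P_Q$ and $\vol(Q)$ are computed directly. For the other pieces, apply Proposition~\ref{prop:step} from the bottom up. Each step multiplies the error in the projections by at most $(N/\gamma)^{c_2}$, where $c_2$ is an absolute constant. At depth $d$, use the tolerance
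\[
\eta_d:=\varepsilon\,(\gamma/N)^{c_3(d+1)},
\]
where $c_3\geq c_2$ is a sufficiently large constant. Then all hypotheses hold, and $\log(1/\eta_d)=\Ot(1)$ for $d\leq D$. The total number of operations is $\Ot(N)$.

Finally, $|\det K|=\vol(\Gamma)$ is the product of the volumes of the single vertices and of at most $ND$ ratios $\vol(Q)/\prod_i\vol(Q_i)$. For large $c_3$, each ratio has been computed to relative error at most $\varepsilon/(2ND)$. So the product has relative error at most $\varepsilon$.
\end{proof}

\begin{remark}
Along the way, the algorithm computes the boundary measurement of every piece $Q$, in the form of the matrix $P_Q$, in $\Ot(v(Q)+b(Q)^2)$ operations. Up to logarithms, this is the size of the input plus the size of the output.
\end{remark}

\section{Electrical networks and the Ising model}\label{sec:models}

\subsection{Spanning trees}

\begin{proof}[Proof of Theorem~\ref{thm:models}(1)]
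The weighted number of spanning trees is multiplicative over $2$-connected components and bridges, so we may assume that $G$ is $2$-connected. We use the bipartite graph $G_+$ of the generalized Temperley bijection \cite{KPW}. Its black vertices are the edges of $G$, and its white vertices are the vertices and faces of $G$. Remove the white vertices for the outer face and for one vertex on it.

Orient the edges of $G$, and let $\delta$ and $\delta^*$ be the incidence matrices of $G$ and its dual, without the removed columns. Let $c$ be the diagonal matrix of conductances. Then
\[
K:=\begin{bmatrix}c^{1/2}\delta&c^{-1/2}\delta^*\end{bmatrix}
\]
is a Kasteleyn matrix for $G_+$. Since $\delta^T\delta^*=0$, the matrix $K^TK$ is the direct sum of the reduced Laplacians of $G$ and its dual. Both graphs are connected and have conductances in $[1/U,U]$, so $\kappa\leq(NU)^{O(1)}$. By the matrix-tree theorem and planar duality, the weighted number of spanning trees is $|\det K|\prod_ec(e)^{1/2}$. Now apply Theorem~\ref{thm:alg}.
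\end{proof}

\subsection{The Ising model}

The Ising partition function is
\[
Z_{\rm Ising}:=\sum_{\tau\in\{\pm1\}^{V(G)}}\exp\sum_{e=uv}J_e\tau_u\tau_v.
\]
Form a planar bipartite graph $G_\square$ by replacing each edge $e$ of $G$ by a square. The two sides parallel to $e$ have weight $\tanh2J_e$, and the other two have weight $\operatorname{sech}2J_e$. At each corner of $G$, join the two neighboring squares by a \emph{corner edge} of weight $1$. The bosonization identity of Dub\'edat \cite{Dub} (see also \cite{BdT}) states that
\begin{equation}\label{eq:boson}
Z_{\rm Ising}^2=2^N\prod_{e\in E(G)}\cosh(2J_e)\cdot Z_{\rm dimer}(G_\square).
\end{equation}

\begin{example}
If $G$ is a single edge, then $Z_{\rm Ising}=4\cosh J$. Also,
\[
Z_{\rm dimer}(G_\square)=(1+\operatorname{sech}2J)^2+\tanh^22J=2+2\operatorname{sech}2J.
\]
Both sides of \eqref{eq:boson} equal $8+8\cosh2J$.
\end{example}

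\begin{proof}[Proof of Theorem~\ref{thm:models}(2)]
All weights in \eqref{eq:boson} are rational functions of the numbers $e^{-2J_e}$. Embed $G_\square$ so that the squares are bounded faces. Every vertex lies on one square and one corner edge. So the Kasteleyn matrix is $O_1+O_2$, where $O_1$ is a signed permutation matrix coming from the corner edges, and $O_2$ has one $2\times2$ block for each square. The signs around a square have product $-1$, and $\tanh^2+\operatorname{sech}^2=1$. Hence, $O_2$ is orthogonal.

Increase the weights of the corner edges to $1+\theta$, where $\theta:=\varepsilon/(20|E(G)|)$. A perfect matching has $2|E(G)|$ edges and all weights are positive, so $Z_{\rm dimer}$ changes by a factor between $1$ and $e^{\varepsilon/10}$. The new Kasteleyn matrix $(1+\theta)O_1+O_2$ has all its singular values in $[\theta,2+\theta]$. Thus, $\kappa=O(N/\varepsilon)$, whatever the couplings are. Now apply Theorem~\ref{thm:alg} with $\varepsilon/2$ in place of $\varepsilon$.
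\end{proof}

\subsection{The inverse problem}

Let $G$ be a reduced well connected graph with $n$ boundary vertices, so that it has $m=\binom n2$ edges. Let $L(c)$ denote the response matrix for conductances $c$. The electrical twist \cite{Geo} gives an exact formula for the inverse of $c\mapsto L(c)$. The counting argument of Mandache \cite{Man} shows that this inverse is unstable for every choice of $G$.

\begin{corollary}\label{cor:inverse}
There is an absolute constant $c_4>0$ with the following property. If $n$ is large and $\eta:=\exp(-c_4n/\log^2n)$, then there are $c,c'\in[1,2]^{E(G)}$ with
\[
\|L(c)-L(c')\|\leq\eta\qquad\text{and}\qquad\max_e|c(e)-c'(e)|\geq\sqrt\eta.
\]
\end{corollary}

\begin{proof}
Put $t:=\log(1/\eta)$. The cube $[1,2]^{E(G)}$ contains at least $e^{mt/2}$ points whose pairwise distances in the maximum norm are at least $\sqrt\eta$. Their response matrices are circular nonnegative and have norm at most $2n^2$. By Theorem~\ref{thm:rank}(2), these matrices are covered by $\exp O(nt^2\log^2n)$ balls of radius $\eta/2$. For small $c_4$, there are fewer balls than points.
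\end{proof}

\appendix

\section{Notation}

\begin{center}
\begin{tabular}{lll}
$s_j$, $\rk_\eta$ & singular values, numerical rank & Sections 1 and 2\\
$P_X$ & orthogonal projection onto $X$ & Section 1\\
$K$, $\kappa$ & Kasteleyn matrix, bound on its condition number & Theorem~\ref{thm:alg}\\
$M^X$ & matrix of $X$ in a maximal chart & Example~\ref{ex:chart}\\
$\mathcal N$ & Ronkin function & Section 2.3\\
$v(Q)$, $b(Q)$ & numbers of vertices and legs of a piece & Section 5.1\\
$\K_Q$ & equations at the vertices of a piece & Section 6.1\\
$X_Q$, $\vol(Q)$ & boundary measurement and volume of a piece & Section 6.1\\
$E$, $\Pi$ & gluing equations, projection onto legs & Section 6.2
\end{tabular}
\end{center}

\end{document}
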